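\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{\rm(\theenumi)}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\lt}{\operatorname{lt}}

\title{\bf Quantization of integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
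We ask whether the Hamiltonians of a completely integrable system can be
deformed to commuting quantum Hamiltonians. For holomorphic systems with
compact fibers the answer is yes, however bad the singular fibers are: every
Lagrangian fibration of a holomorphic symplectic K\"ahler manifold over a Stein
base is quantizable. A given quantization of the phase space carries the quantum
system exactly when its period vanishes on a smooth fiber. For general Liouville
integrable systems the answer is no. We exhibit a polynomial Hamiltonian in two
degrees of freedom with an independent polynomial integral, and prove that no
quantization of this Hamiltonian has an independent analytic integral.
\end{abstract}

\section{Introduction}

Quantum groups grew out of the effort to quantize integrable systems, and so did
their dynamical counterparts. Xu \cite{Xu} placed the latter in the framework of
quantum groupoids, where the quantum dynamical Yang--Baxter equation comes from a
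twistor. His basic twistor $\exp(\hbar\sum\partial/\partial\lambda_i\otimes h_i)$
is the normal ordered star product on a cotangent bundle, for which the functions
of $\lambda$ remain commutative. More elaborate solutions lead to the commuting
Hamiltonians of Calogero--Moser systems \cite{ABB}. These constructions start from
extra data, such as a Lax matrix and an $r$-matrix. The problem behind them can be
posed without any.

\begin{quote}
{\bf Problem.} Let $f_1,\dots,f_n$ be independent Poisson commuting functions on a
symplectic manifold of dimension $2n$. Are there a deformation quantization of the
manifold and elements $F_i=f_i+O(\hbar)$ with $F_i*F_j=F_j*F_i$ for all $i,j$?
\end{quote}

It has long been known that the obvious choices of $F_i$ may fail to commute
\cite{Carter}, and that correction terms repair this in many examples \cite{Hie}.
For real Lagrangian fiber bundles, that is, in the absence of singular fibers, the
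problem was solved by Reshetikhin and Yakimov \cite{RY}; see also \cite{BrD}. Garay
and van Straten \cite{GvS} identified the obstructions for a general system and
proved that they vanish under additional hypotheses. For holomorphic systems with
compact fibers, the known results concern particular families. The best known is the
quantization of Hitchin's system \cite{Hit} by Beilinson and Drinfeld \cite{BD},
which rests on the center of an affine Lie algebra at the critical level. Another is
the elliptic Calogero--Moser family of \cite{EFMV}. Nekrasov and Witten \cite{NW}
gave a physical argument for the systems arising in gauge theory. To our knowledge,
there has been neither a general existence theorem allowing arbitrary singular
fibers nor an example which resists all correction terms. We supply both.

Our first result concerns a Lagrangian fibration $f:X\to B$, that is, a proper map
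with connected Lagrangian general fiber from a holomorphic symplectic K\"ahler
manifold. This is the usual geometric form of an algebraically completely integrable
system \cite{DM}. A quantization $\cA$ of $X$ has a period in
$\hbar H^2(X,\C)[[\hbar]]$. We prove in Theorem \ref{thm:main} that $f_*\cA$ is a
commutative flat deformation of $\cO_B$ if and only if the period vanishes on a
smooth fiber. We also prove that such quantizations exist when $B$ is Stein, and when
$X$ is a compact irreducible symplectic manifold. So the Problem has a positive
answer for all these systems. The condition on the period is the analogue of the one
in \cite{RY}, and it plays the part of the critical level. For systems which complete a
cotangent bundle, the quantum Hamiltonians are differential operators, with no formal
parameter (Theorem \ref{thm:diff}).

The proof has two steps. Near a smooth fiber we solve Fedosov's equation exactly, and
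find that no obstruction occurs there. Every global obstruction is therefore a torsion
section of some $R^if_*\cO_X$. Since the canonical bundle of $X$ is trivial, these
sheaves are torsion free by a theorem of Koll\'ar \cite{Kol} and Takegoshi \cite{Tak}.
The idea of showing that an obstruction is torsion, and then excluding torsion, is due
to Garay and van Straten.

Our second result is that Liouville integrability alone is not enough. On $\R^4$, with
coordinates $x,y$ and momenta $p_x,p_y$, the polynomials
\begin{equation}\label{eq:FH}
F=(2x^3+2x^2y-3xy^2)\,p_x+21y^3\,p_y,\qquad H=x^{11}(x+4y)\,p_x^4
\end{equation}
are independent and Poisson commute. We prove in Theorem \ref{thm:counter} that for
every star product near the origin and every $\widehat F=F+O(\hbar)$, the classical
limit of any element commuting with $\widehat F$ has as its Taylor series a power
series in $F$. Thus $H$ does not survive quantization, and no other analytic integral
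can take its place. The reason is that a quantum integral would be an ordinary
differential operator with two singular points of different ramification. These
prescribe more characteristic exponents than its order allows.

Section 2 sets up Fedosov connections and their obstruction theory. Section 3 treats a
neighborhood of a smooth fiber, and Section 4 contains the global theorems. The system
(\ref{eq:FH}) is studied in Section 5, which is independent of Sections 2--4. Section 6
contains an auxiliary computation and some questions.

\section{Preliminaries on Fedosov connections}

This section recalls the holomorphic form of Fedosov's construction
\cite{Fed,NT}; see \cite{BK} for the algebraic one. Let $(X,\omega)$ be a holomorphic
symplectic manifold of dimension $2n$. In Darboux coordinates
$\omega=\sum d\lambda_i\wedge d\varphi_i$ our convention is
$\{\varphi_i,\lambda_j\}=\delta_{ij}$.

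\begin{defi}
A quantization of $X$ is a sheaf $\cA$ of $\C[[\hbar]]$-algebras with an
identification $\cA/\hbar\cA=\cO_X$, which is locally $\cO_X[[\hbar]]$ with a star
product given by holomorphic bidifferential operators and satisfying
$[a,b]=\hbar\{a,b\}+O(\hbar^2)$.
\end{defi}

Let $W_0$ be the bundle of formal power series on the holomorphic tangent spaces of
$X$. Let $W=W_0[[\hbar]]$, with the fiberwise Moyal product. We write $(\eta,\zeta)$ for
linear coordinates on a tangent space with $\{\zeta_i,\eta_j\}=\delta_{ij}$. The Moyal
formula shows that
\begin{equation}\label{eq:exact}
[a,b]=\hbar\{a,b\}\quad\mbox{if $a$ and $b$ both have degree at most one in $\zeta$.}
\end{equation}
For an open set $V\subset X$, we denote by $\Omega^\bullet(V,W)$ and
$\Omega^\bullet(V,W_0)$ the smooth complex differential forms with values in these
bundles. They contain the scalar forms.

A {\em Darboux field} is a smooth family of Poisson isomorphisms
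$\widehat\cO_{X,x}\to (W_0)_x$, $x\in X$, inducing the identity on cotangent spaces. At
each point these isomorphisms form a torsor under a prounipotent group. Hence Darboux
fields exist, and any two differ by $\exp\{u,\cdot\}$, where $u$ is a smooth section of
$W_0$ with no terms of degree less than three.

A Darboux field gives a flat connection $D_0$ on $W_0$, whose flat sections are the
Taylor expansions of holomorphic functions. In a smooth symplectic frame,
$D_0=d+\{A_0,\cdot\}$ for a unique $W_0$-valued one-form $A_0$ without constant term. A
change of frame adds a quadratic term to $A_0$. For the field given by translations in
a Darboux chart, $A_0=\sum(\eta_i\,d\varphi_i-\zeta_i\,d\lambda_i)$. From this local
form one reads off two standard facts. First,
$$dA_0+\tfrac12\{A_0,A_0\}=-\omega .$$
Second, $(\Omega^\bullet(\cdot,W_0),D_0)$ is a fine resolution of $\cO_X$. In
particular it computes $H^\bullet(V,\cO)$, and the inclusion of scalar forms induces
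the natural map $H^\bullet(V,\C)\to H^\bullet(V,\cO)$.

By a {\em connection} we mean a series $A=A_0+\hbar A_1+\hbar^2A_2+\cdots$, where $A_0$
comes from a Darboux field and $A_k\in\Omega^1(X,W_0)$ for $k\geq1$. The operator and
the curvature
$$D=d+\hbar^{-1}[A,\cdot],\qquad \cR(A)=dA+(2\hbar)^{-1}[A,A]$$
do not depend on the frame. They satisfy $D^2=\hbar^{-1}[\cR(A),\cdot]$ and
$D\cR(A)=0$.

\begin{defi}
Let $\Omega=\hbar\Omega_1+\hbar^2\Omega_2+\cdots$ be a series of closed scalar
two-forms. A connection $A$ is an $\Omega$-solution of order $k$ if
$\cR(A)\equiv-\omega+\Omega$ modulo $\hbar^{k+1}$. If equality holds, we call $A$ an
$\Omega$-solution, or a solution of order $\infty$.
\end{defi}

Every connection is a solution of order $0$.

\begin{thm}[\cite{Fed,NT}]
If $A$ is an $\Omega$-solution, the sheaf $\cA$ of $D$-flat sections of $W$ is a
quantization of $X$, and $(\Omega^\bullet(\cdot,W),D)$ is a fine resolution of $\cA$.
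Every quantization is obtained in this way, and the class of $\Omega$ in
$\hbar H^2(X,\C)[[\hbar]]$ depends only on $\cA$.
\end{thm}

We call this class the {\em period} of $\cA$, omitting the customary leading term
$[\omega]$.

Let $u$ be a section of $\hbar W$, or a section of $W_0$ with no terms of degree less
than three. The automorphism $e^{\ad u/\hbar}$ of $W$ conjugates $D$ to the operator of
the connection
$$A^u=A-\sum_{m\geq0}\frac{(\ad u/\hbar)^m}{(m+1)!}\,Du,
\qquad\mbox{with}\qquad \cR(A^u)=e^{\ad u/\hbar}\,\cR(A).$$
Convergent products of these operations are called {\em gauge transformations}. They
preserve $\Omega$-solutions of each order. Using them, we may replace the Darboux field
by any other.

\begin{lem}\label{lem:obs}
\begin{enumerate}
\item An $\Omega$-solution $A$ of finite order $k$ has an obstruction class
$o(A)\in H^2(X,\cO)$. It depends only on $A$ modulo $\hbar^{k+1}$, is gauge invariant,
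and is compatible with restriction to open sets. It vanishes if and only if $A$ can be
made a solution of order $k+1$ by changing $A_{k+1}$.
\item Let $k\geq 1$, let $A$ be an $\Omega$-solution of order $k$, and let
$A'\equiv A+\hbar^ka$ modulo $\hbar^{k+1}$. Then $A'$ is an $\Omega$-solution of order
$k$ if and only if $D_0a=0$. The gauge transformation given by $\hbar^ku$ changes $A$
by $-\hbar^kD_0u$ modulo $\hbar^{k+1}$.
\end{enumerate}
\end{lem}
\begin{proof}
For $j\geq1$ we have $\cR(A+\hbar^ja)\equiv\cR(A)+\hbar^jD_0a$ modulo $\hbar^{j+1}$.
Together with the formula for $A^u$, this gives (ii). For (i), write
$\cR(A)+\omega-\Omega\equiv\hbar^{k+1}\beta$ modulo $\hbar^{k+2}$. Since $D\cR(A)=0$ and
$\omega,\Omega$ are closed, $D_0\beta=0$. Put $o(A)=[\beta]$. Changing $A_{k+1}$ by $a$
changes $\beta$ by $D_0a$, and the remaining assertions follow.
\end{proof}

\section{Quantization near a smooth fiber}

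\begin{defi}
A Lagrangian fibration is a proper surjective holomorphic map $f:X\to B$ with connected
fibers, where $X$ is a connected K\"ahler manifold with a holomorphic symplectic form,
$B$ is a normal complex space, and the general fiber is Lagrangian.
\end{defi}

Thus $f_*\cO_X=\cO_B$. We write $X_V=f^{-1}(V)$. Let $B^\circ$ be the set of smooth
points of $B$ over which $f$ is a submersion, and call the fibers over $B^\circ$ the
{\em smooth fibers}. The set $B^\circ$ is connected and dense. So a class in
$H^2(X,\C)$ which vanishes on one smooth fiber vanishes on all of them.

By the holomorphic action--angle theorem \cite{DM}, each point of $B^\circ$ has
arbitrarily small neighborhoods $U$, which are balls with coordinates $\lambda_i$, such
that
$$X_U\cong T^*U/(\Z\,dS_1+\cdots+\Z\,dS_{2n})$$
as symplectic manifolds over $U$. Here $S_a\in\cO(U)$, and the $dS_a$ are linearly
independent over $\R$ at each point. We call such a $U$ a {\em standard ball}, and fix
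one for the rest of this section.

Write a point of $X_U$ as $\varphi=\sum\theta^adS_a(\lambda)$ with $\theta^a\in\R/\Z$.
At the point $(\lambda,\theta)$, we give a nearby point $(\lambda',\varphi')$ the
coordinates
$$\eta_i=\lambda'_i-\lambda_i,\qquad
\zeta_i=\varphi_i'-\sum_a\theta^a\,\partial_iS_a(\lambda').$$
These are Darboux coordinates, and they are unchanged by lattice translations. So they
define a Darboux field and a frame on all of $X_U$. The Taylor expansions of $\lambda_i$
and $\varphi_i$ are $\lambda_i+\eta_i$ and
$\zeta_i+\sum\theta^a\partial_iS_a(\lambda+\eta)$. Both must be flat, which gives
\begin{equation}\label{eq:model}
A_0=-\sum_i\zeta_i\,d\lambda_i+\sum_a\big(S_a(\lambda+\eta)-S_a(\lambda)\big)\,d\theta^a .
\end{equation}

Let $\cP^\bullet\subset\Omega^\bullet(X_U,W_0)$ consist of the forms which do not depend
on $\zeta$. On $\cP^\bullet$ the differential is
$D_0=d-\sum d\lambda_i\,\partial/\partial\eta_i$. Let $\cK^i\subset\cP^i$ be the space
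of forms
$$\sum g_{a_1\dots a_i}(\lambda+\eta)\,d\theta^{a_1}\wedge\cdots\wedge d\theta^{a_i},
\qquad g_{a_1\dots a_i}\in\cO(U).$$
All of these are $D_0$-closed.

\begin{lem}\label{lem:model}
\begin{enumerate}
\item For $P\in\hbar\cP^1[[\hbar]]$ one has $\cR(A_0+P)=-\omega+D_0P$, and the operator
$D$ of $A_0+P$ agrees with $D_0$ on $\cP^\bullet[[\hbar]]$.
\item The map $\cK^i\to H^i(X_U,\cO)$ is surjective for every $i$.
\end{enumerate}
\end{lem}
\begin{proof}
The form (\ref{eq:model}) has degree one in $\zeta$, and functions of $\eta$ commute
with each other. So (i) follows from (\ref{eq:exact}).

Over $U$ the sheaf $R^if_*\cO$ is locally free, and its fiber at $\lambda$ is
$H^i(X_\lambda,\cO)$. The fiber $X_\lambda$ is a complex torus, so this space is spanned
by the classes of the constant $i$-forms in the $d\theta^a$. These classes therefore
generate $R^if_*\cO$ over $U$. As $U$ is Stein, they generate
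$H^i(X_U,\cO)=H^0(U,R^if_*\cO)$ over $\cO(U)$.
\end{proof}

\begin{pro}\label{pro:normal}
Suppose that $\Omega=d\alpha$ on $X_U$, where $\alpha$ is a series of scalar one-forms
divisible by $\hbar$. Let $A$ be an $\Omega$-solution of order $k\leq\infty$ on $X_U$.
After a gauge transformation,
$$A\equiv A_0+\alpha+P\pmod{\hbar^{k+1}}\qquad\mbox{for some }P\in\hbar\cK^1[[\hbar]],$$
where $A_0$ is given by (\ref{eq:model}). The right-hand side is an $\Omega$-solution of
order $\infty$.
\end{pro}
\begin{proof}
The last assertion is Lemma \ref{lem:model}(i). A first gauge transformation makes the
Darboux field of $A$ the one above. Suppose that the congruence holds modulo $\hbar^j$,
where $1\leq j\leq k$. By Lemma \ref{lem:obs}(ii), the two sides differ at order
$\hbar^j$ by a $D_0$-closed one-form. By Lemma \ref{lem:model}(ii), this form equals
$P'+D_0u$ with $P'\in\cK^1$. Add $\hbar^jP'$ to $P$ and apply the gauge transformation
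given by $\hbar^ju$. The congruence then holds modulo $\hbar^{j+1}$. For $k=\infty$ the
process converges $\hbar$-adically.
\end{proof}

\begin{cor}\label{cor:local}
Suppose that $[\Omega]$ vanishes on a smooth fiber, and let $A$ be an $\Omega$-solution
of order $k$ on $X_U$.
\begin{enumerate}
\item If $k<\infty$, then $o(A)=0$.
\item If $k=\infty$, then $\cA(X_U)\cong\cO(U)[[\hbar]]$ as an algebra. Moreover, any
$a\in\Omega^i(X_U,W)$ with $Da\equiv0$ modulo $\hbar^m$ is congruent modulo $\hbar^m$ to
a $D$-closed form.
\end{enumerate}
\end{cor}
\begin{proof}
Since $X_U$ retracts onto a fiber, $\Omega$ is exact on $X_U$ and Proposition
\ref{pro:normal} applies. This gives (i).

In (ii) we may take $A=A_0+\alpha+P$. Then $\cK^\bullet$ consists of $D$-closed forms.
The leading term of a flat section is a holomorphic function on $X_U$, so it lies in
$\cK^0$. Subtracting it and repeating shows that $\cA(X_U)=\cK^0[[\hbar]]$, which is the
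algebra $\cO(U)[[\hbar]]$.

For the last assertion we use induction on $m$, the case $m=0$ being empty. If $m\geq1$,
the leading term of $a$ is $D_0$-closed, so it equals $c+D_0b$ with $c\in\cK^i$. Then
$a-c-Db=\hbar a'$ with $Da'\equiv0$ modulo $\hbar^{m-1}$, and the induction hypothesis
applies to $a'$.
\end{proof}

The hypothesis on $\Omega$ cannot be dropped.

\begin{pro}\label{pro:converse}
Let $A$ be an $\Omega$-solution on $X_U$. If $\lambda_1,\dots,\lambda_n$ lift to commuting
elements of $\cA(X_U)$, then $\Omega$ is exact on the fibers over $U$.
\end{pro}
\begin{proof}
We may assume that $A_0$ is (\ref{eq:model}). Let $F_i$ be the lifts, and suppose that
$F_i\equiv\lambda_i+\eta_i+\hbar^kw_i$ modulo $\hbar^{k+1}$, where $k\geq1$. The
coefficient of $\hbar^{k+1}$ in $[F_i,F_j]=0$ gives
$\partial w_i/\partial\zeta_j=\partial w_j/\partial\zeta_i$. Hence
$w_i=\partial u/\partial\zeta_i=\{u,\eta_i\}$ for a smooth section $u$ of $W_0$. The gauge
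transformation given by $-\hbar^ku$ removes all the $w_i$. By induction we may assume
that $F_i=\lambda_i+\eta_i$.

These sections are now flat for both $A$ and $A_0$. So $P=A-A_0$ commutes with every
$\eta_i$, which means that $P\in\hbar\cP^1[[\hbar]]$. By Lemma \ref{lem:model}(i),
$\Omega=D_0P$. Restrict this identity to a fiber, where $d\lambda_i=0$, and put $\eta=0$.
It then says that $\Omega$ is exact on the fiber.
\end{proof}

\section{Quantization of Lagrangian fibrations}

The singular fibers enter only through the following theorem. It is due to Koll\'ar for
projective varieties, and to Takegoshi in the form stated.

\begin{thm}[\cite{Kol,Tak}]\label{thm:kollar}
Let $f:X\to B$ be a proper surjective holomorphic map from a connected K\"ahler manifold
to a reduced irreducible complex space. Then $R^if_*K_X$ is torsion free for every $i$.
\end{thm}

From now on $f:X\to B$ is a Lagrangian fibration.

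\begin{lem}\label{lem:inj}
Let $V\subset B$ be a connected Stein open set and $U\subset V$ a standard ball. The
restriction $H^i(X_V,\cO)\to H^i(X_U,\cO)$ is injective for every $i$.
\end{lem}
\begin{proof}
The form $\omega^n$ trivializes $K_X$, so the coherent sheaf $R^if_*\cO_X$ is torsion
free. Since $U$ and $V$ are Stein, the two groups are its spaces of sections over $V$ and
over $U$. The space $V$ is normal and connected, hence irreducible. A section which
vanishes on $U$ is thus supported on a proper analytic subset of $V$, and so it is zero.
\end{proof}

\begin{pro}\label{pro:exist}
Suppose that $B$ is Stein and that $[\Omega]$ vanishes on a smooth fiber. Then every
$\Omega$-solution of finite order $k$ on $X$ is congruent modulo $\hbar^{k+1}$ to an
$\Omega$-solution.
\end{pro}
\begin{proof}
By Corollary \ref{cor:local}(i), the class $o(A)$ restricts to zero on $X_U$. By Lemma
\ref{lem:inj} it is zero. So we can raise the order by one without changing $A$ modulo
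$\hbar^{k+1}$. Repeat this indefinitely.
\end{proof}

\begin{pro}\label{pro:lift}
Let $\cA$ be a quantization of $X$ whose period vanishes on a smooth fiber, and let
$V\subset B$ be a connected Stein open set. Then $H^i(X_V,\cA)\to H^i(X_V,\cO)$ is
surjective for every $i$, and the algebra $\cA(X_V)$ is commutative.
\end{pro}
\begin{proof}
Choose a standard ball $U\subset V$. Let $a\in\Omega^i(X_V,W)$ satisfy $Da=\hbar^m\beta$
with $m\geq1$. Then $D\beta=0$, so the leading term of $\beta$ defines a class in
$H^{i+1}(X_V,\cO)$. By Corollary \ref{cor:local}(ii), on $X_U$ the form $a$ is the sum of
a $D$-closed form and a form $\hbar^mb$. Hence $\beta=Db$ on $X_U$, and the class
restricts to zero there. By Lemma \ref{lem:inj} the class is zero. We can therefore change
$a$ by a multiple of $\hbar^m$ so that $Da\equiv0$ modulo $\hbar^{m+1}$. Starting from a
$D_0$-closed form and iterating proves the surjectivity.

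The leading term of a section of $\cA$ is a holomorphic function, and $X_V$ is connected.
So $\cA(X_V)\to\cA(X_U)$ is injective. Its target is commutative by Corollary
\ref{cor:local}(ii).
\end{proof}

We can now state the main theorem.

\begin{thm}\label{thm:main}
Let $f:X\to B$ be a Lagrangian fibration.
\begin{enumerate}
\item For a quantization $\cA$ of $X$, the following conditions are equivalent:
\begin{enumerate}
\item the period of $\cA$ vanishes on a smooth fiber;
\item for every Stein open set $V\subset B$, the algebra $\cA(X_V)$ is commutative and
$\cA(X_V)/\hbar\cA(X_V)=\cO(V)$;
\item over some standard ball, the coordinates $\lambda_1,\dots,\lambda_n$ lift to
commuting sections of $\cA$.
\end{enumerate}
When they hold, $H^i(X_V,\cA)\to H^i(X_V,\cO)$ is surjective for all $i$ and all Stein
open sets $V$.
\item If $B$ is Stein, every class in $\hbar H^2(X,\C)[[\hbar]]$ which vanishes on a
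smooth fiber, and in particular the zero class, is the period of a quantization. In any
such quantization all holomorphic functions on $B$ lift to mutually commuting global
sections.
\item If $X$ is compact and $\dim H^2(X,\cO)=1$, then $X$ has a quantization satisfying
the conditions in (i).
\end{enumerate}
\end{thm}
\begin{proof}
In (i), Proposition \ref{pro:lift} applied to the components of $V$ shows that (a) implies
(b) and the last assertion. Clearly (b) implies (c). That (c) implies (a) is Proposition
\ref{pro:converse}.

Part (ii) follows from Proposition \ref{pro:exist} with $k=0$, together with (i).

In (iii), the space $H^2(X,\cO)$ is spanned by the class of the closed form
$\overline\omega$. Given an $\Omega$-solution of order $k$, we can thus cancel its
obstruction by adding a multiple of $\hbar^{k+1}\overline\omega$ to $\Omega$. Starting from
$\Omega=0$, we obtain a solution with $\Omega\in\hbar\C[[\hbar]]\,\overline\omega$. This form
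vanishes on the smooth fibers, because they are Lagrangian.
\end{proof}

\noindent{\bf Example 4.1} Part (ii) applies to the Hitchin system on any smooth moduli
space of Higgs bundles with proper Hitchin map. Part (iii) applies to every Lagrangian
fibration of a compact irreducible symplectic manifold, for instance to the
Beauville--Mukai systems on smooth compact moduli spaces of sheaves on K3 surfaces. No Lax
matrix or $r$-matrix is needed.

\medskip
\noindent{\bf Remark.} For projective fibrations over a smooth base, Matsushita \cite{Mat}
proved that $R^if_*\cO_X\cong\Omega^i_B$. In that case the last assertion of (i) says that
the differential forms on the base are quantized along with the functions. For Hitchin's
system, compare the theorem of Frenkel and Teleman \cite{FT}.

\medskip
The quantum Hamiltonians also quantize the fibers, including the singular and nonreduced
ones. For a single smooth Lagrangian subvariety, see \cite{BGKP}.

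\begin{cor}
Let $\cA$ satisfy the conditions of Theorem \ref{thm:main}(i). Let $b$ be a smooth point of
$B$ whose fiber has dimension $n$. Then there is a left $\cA$-module without
$\hbar$-torsion whose reduction modulo $\hbar$ is the structure sheaf of the
scheme-theoretic fiber $X_b$.
\end{cor}
\begin{proof}
Lift local coordinates centered at $b$ to commuting elements $F_i$, and form the Koszul
complex of the right multiplications by the $F_i$ on $\cA$. Modulo $\hbar$ it is the Koszul
complex of a regular sequence, so its reduction has no first homology. By the long exact
sequence, multiplication by $\hbar$ is injective on $\cA/\sum\cA F_i$. This is the required
module.
\end{proof}

We end the section with a consequence which involves no formal parameter. Let $Y$ be a
complex manifold. The sheaf of differential operators on half-forms $K_Y^{1/2}$ is defined
whether or not a square root of $K_Y$ exists. Let $\cW_Y$ be the quantization of $T^*Y$
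which over each coordinate chart of $Y$ is $\cO[[\hbar]]$ with the Moyal product, the charts
being glued by the transformation rule for Weyl symbols of operators on half-forms.

It is well known that $\cW_Y$ comes from a solution with $\Omega=0$. We recall the reason.
Choose a smooth family of formal coordinates on $Y$, and take their cotangent lifts as the
Darboux field. Then $A_0$ has degree at most one in $\zeta$, so $\cR(A_0)=-\omega$ by
(\ref{eq:exact}). The Weyl quantization of the symbol of a vector field is its Lie
derivative on half-forms. So the flat sections transform as those of $\cW_Y$ do.

\begin{thm}\label{thm:diff}
Let $f:X\to B$ be a Lagrangian fibration with $B$ Stein. Suppose that $T^*Y$ is
symplectically isomorphic to the complement in $X$ of a closed analytic subset of
codimension at least three. Then the global differential operators on $K_Y^{1/2}$ commute
with each other, and every element of $H^0(Y,S^mTY)$ is the principal symbol of one of them.
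\end{thm}
\begin{proof}
Put $Z=T^*Y\subset X$. By Scheja's extension theorem \cite{Sch},
$H^i(X,\cO)=H^i(Z,\cO)$ for $i=0,1$. Let $A'$ be a solution on $Z$ with $\Omega=0$ which
defines $\cW_Y$. Let $A$ be a solution on $X$ with $\Omega=0$. After a gauge transformation
of $A'$, the two agree on $Z$ modulo $\hbar$.

Suppose that they agree modulo $\hbar^k$. Their difference at order $\hbar^k$ is
$D_0$-closed, so it equals $a|_Z+D_0u$, where $a$ is a $D_0$-closed form on $X$. By Lemma
\ref{lem:obs}(ii) and Proposition \ref{pro:exist}, we can replace $A$ by a solution
congruent to $A+\hbar^ka$ modulo $\hbar^{k+1}$. A gauge transformation of $A'$ removes
$D_0u$. The two then agree modulo $\hbar^{k+1}$. In the limit we obtain a quantization
$\cA$ of $X$ with period zero such that $\cA|_Z\cong\cW_Y$.

By Theorem \ref{thm:main}, $\cA(X)$ is commutative and maps onto $\cO(X)=\cO(Z)$. Subtracting
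leading terms one at a time gives $\cW_Y(Z)=\cA(X)$. The gluing rule of $\cW_Y$ respects the
total degree in $\hbar$ and the momenta, and its sections of degree $m$ are the operators
$\hbar^mP$ with $P$ of order at most $m$. So these operators commute. Given a symbol of
degree $m$, lift it to $\cW_Y(Z)$ and take the component of degree $m$.
\end{proof}

If $Y$ is the moduli space of stable bundles of coprime rank and degree with fixed
determinant, on a curve of large genus, then the hypothesis holds with $X$ the moduli space
of Higgs bundles. One recovers in this case the commuting operators of \cite{BD}, with no use
of affine Lie algebras.

\section{An integrable system without quantization}

We now turn to the system (\ref{eq:FH}). The function $F$ is the symbol of the vector field
$$v=(2x^3+2x^2y-3xy^2)\,\partial_x+21y^3\,\partial_y .$$
Put $a=x-3y$ and $b=x+4y$. The field $v$ has four invariant lines:
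\begin{equation}\label{eq:cof}
\begin{aligned}
v(x)/x&=2x^2+2xy-3y^2,&\qquad v(y)/y&=21y^2,\\
v(a)/a&=2x^2+8xy+21y^2,& v(b)/b&=2x^2-6xy+21y^2 .
\end{aligned}
\end{equation}
Define
$$I=\frac{a^4b^3}{x^7y^8},\qquad \vartheta=\frac{abx}{84y^2}\,\partial_x .$$
From (\ref{eq:cof}) and $\partial_x\log I=84y^2/(abx)$ we get
$$v(I)=0,\qquad v(y^{-2})=-42,\qquad \vartheta(I)=I,\qquad \vartheta(y^{-2})=0 .$$
Hence $[v,\vartheta]=0$. Let $s$ be the symbol of $\vartheta$. Both $I$ and $s$ Poisson commute
with $F$, and
$$H=84^4\,I^{-1}s^4 .$$
So $\{F,H\}=0$. The functions $F$ and $H$ are independent, since only $F$ involves $p_y$.

We give $x,y$ {\em weight} $1$, and $\partial_x,\partial_y,p_x,p_y$ weight $-1$. Then $v$,
$\vartheta$ and $I$ are homogeneous of weights $2$, $0$ and $-8$.

\begin{lem}\label{lem:first}
A nonzero homogeneous rational function $r(x,y)$ with $v(r)=0$ is a constant multiple of
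$I^{-e}$ for some $e\in\Z$.
\end{lem}
\begin{proof}
Let $w$ be the weight of $r$. The function $r^8I^w$ is killed by $v$ and by
$x\partial_x+y\partial_y$. These fields are independent where $xyab\neq0$, so the function is
constant. Comparing orders along $b=0$ shows that $8$ divides $3w$. Thus $w=8e$, and $rI^e$ is
constant.
\end{proof}

Let $\cS$ be the algebra of differential operators in $\partial_x$ alone, with coefficients in
$\C[[x,y]][y^{-1}]$. Each element of $\cS$ is a series of homogeneous components, whose weights
are bounded below and whose coefficients lie in $\C[x,y,y^{-1}]$.

The next lemma is the source of the obstruction. Notice that $H$ has weight $8$ and degree only
$4$ in the momenta.

\begin{lem}\label{lem:exp}
Let $\psi_2$ be a quadratic form in $x,y$. Let $Q\in\cS$ be nonzero, homogeneous, and commute with
$v+\psi_2$. Then $Q$ has weight $8e$ for some $e\in\Z$, and its order is at least $6e$.
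\end{lem}
\begin{proof}
By (\ref{eq:cof}), the forms $v(a)/a$, $v(b)/b$, $v(y)/y$ are a basis of the quadratic forms. So
$v+\psi_2=g^{-1}\circ v\circ g$ with $g=a^\alpha b^\beta y^\gamma$, for some complex exponents. The
operator $gQg^{-1}$ has rational coefficients and commutes with $v$. Write it as
$\sum r_j\vartheta^j$. Each $r_j$ is killed by $v$ and has the weight of $Q$. By Lemma
\ref{lem:first}, this weight is $8e$, and
$$gQg^{-1}=I^{-e}R(\vartheta)$$
for a polynomial $R$ whose degree is the order of $Q$. There is nothing more to prove if $e\leq0$,
so let $e\geq1$.

Put $y=1$. Then $Q$ is an ordinary differential operator with polynomial coefficients. Near the point
$a=0$, the operator $I^{-e}R(\vartheta)$ therefore preserves the space of functions of the form
$a^\alpha$ times a holomorphic function. Since $I$ is $a^4$ times a unit, this space contains
$I^\sigma$ for $\sigma=(\alpha+m)/4$ and all integers $m\geq0$. The operator sends $I^\sigma$ to
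$R(\sigma)I^{\sigma-e}$. For $m<4e$ this lies in the same space only if $R(\sigma)=0$. The same
argument applies at $b=0$, where $I$ is $b^3$ times a unit. Hence $R$ vanishes on both sets
$$\Big\{\frac{\alpha+m}{4}:0\leq m<4e\Big\},\qquad\Big\{\frac{\beta+m}{3}:0\leq m<3e\Big\}.$$
The difference of two points lying in both sets belongs to $\frac14\Z\cap\frac13\Z=\Z$, and has
absolute value less than $e$. So the sets have at most $e$ points in common, and
$\deg R\geq4e+3e-e=6e$.
\end{proof}

Now fix an arbitrary series $\psi\in\C[[x,y]]$ without constant term, with homogeneous components
$\psi_1,\psi_2,\dots$, and put
$$V=v+\psi .$$

\begin{lem}\label{lem:linear}
If an element $Q\in\cS$ of positive order commutes with $V$, then $\psi_1$ is a multiple of $y$.
\end{lem}
\begin{proof}
We work in the field of series $\sum_{w\geq w_0}r_w$, where $r_w$ is a homogeneous rational function of
weight $w$. Write $Q=q\vartheta^j+q'\vartheta^{j-1}+\cdots$ with $q\neq0$ and $j\geq1$. Since
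$[V,\vartheta]=-\vartheta(\psi)$, the two highest coefficients of $[V,Q]=0$ give
$$v(q)=0,\qquad v(q')=jq\,\vartheta(\psi).$$
Thus $\vartheta(\psi)=v(q'/jq)$. Let $\psi_1=\mu x+\mu'y$ and take the components of weight one. We find
that $\mu\,abx/(84y^2)=v(r)$ for a homogeneous rational function $r$ of weight $-1$. By Lemma
\ref{lem:appendix} below, $\mu=0$.
\end{proof}

To pass from homogeneous operators to arbitrary ones, fix an irrational number $\kappa$ with
$1<\kappa<4/3$. To a monomial in $x,y^{\pm1},\partial_x,\partial_y$ we assign the value
$$\nu=\mbox{weight}-\kappa\cdot\mbox{order}.$$
Let $P$ be a nonzero differential operator with coefficients in $\C[[x,y]][y^{-1}]$, written with the
derivatives on the right. Let $\nu(P)$ be the least value of its monomials. Its {\em leading term} $\lt(P)$
is the sum of the monomials of that value, with $\partial_x,\partial_y$ replaced by $p_x,p_y$. As $\kappa$ is
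irrational, $\lt(P)$ is homogeneous both in weight and in the momenta.

In the product formula for operators, each contraction of a derivative with a coefficient raises $\nu$ by
$\kappa$. Hence $\lt(PP')=\lt(P)\lt(P')$, and the leading terms of commuting operators Poisson commute. Since
$\nu(v)=2-\kappa<1$, we have $\lt(V)=F$, whatever $\psi$ is.

\begin{lem}\label{lem:lead}
Let $Q\in\cS$ be nonzero and commute with $V$. Then $\lt(Q)$ is a constant multiple of $I^{-e}s^j$, where
$j\geq6e$ and $j\geq-7e$.
\end{lem}
\begin{proof}
We have $\lt(Q)=r\,s^j$ with $r$ homogeneous and rational. This Poisson commutes with $F$, so $v(r)=0$, and $r$
is a multiple of $I^{-e}$ by Lemma \ref{lem:first}. The order of $I^{-e}s^j$ along $x=0$ is $7e+j$. It is
nonnegative because the coefficients of $Q$ have no pole there.

If $Q$ has order zero, then $j=0$, and regularity along $a=0$ gives $e\leq0$, as required. Suppose that $Q$
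has positive order. By Lemma \ref{lem:linear}, $\psi_1$ is a function of $y$, so it commutes with $Q$. Hence $Q$
commutes with $V-\psi_1$, whose component of lowest weight is $v+\psi_2$. The component $Q_0$ of lowest weight in
$Q$ therefore commutes with $v+\psi_2$. By Lemma \ref{lem:exp}, $Q_0$ has weight $8e_0$ and order $j_0\geq6e_0$.
By the definitions of $Q_0$ and $\lt(Q)$,
$$e\geq e_0,\qquad 8e-\kappa j\leq 8e_0-\kappa j_0 .$$
Since $8/\kappa>6$, it follows that $j\geq j_0+(8/\kappa)(e-e_0)\geq6e$.
\end{proof}

The classical integrals allowed by these two inequalities have poles along the fourth invariant line, unless they
are functions of $F$.

\begin{lem}\label{lem:classical}
Let $G$ be a nonzero linear combination of functions $I^{-e}s^jF^k$ with $j\geq6e$ and $j\geq-7e$. Suppose that $G$
is homogeneous in weight and in the momenta, and has no pole along $y=0$. Then $G$ is a constant multiple of a power
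of $F$.
\end{lem}
\begin{proof}
By homogeneity, there are integers $i,m$ such that $j=i+4e$ and $k=m-4e$ in every term. Thus
$$G=s^iF^m\,g(h),\qquad h=\frac{I^{-1}s^4}{F^4}=\frac{H}{84^4F^4},$$
where $g$ is a nonzero Laurent polynomial. The inequalities say that the exponents $e$ of $g$ satisfy
$-i/11\leq e\leq i/2$. So $i\geq0$, and a nonzero root of $g$ has multiplicity at most $i/2+i/11=13i/22$.

We compute orders along the hypersurface $y=0$ of the phase space. The order of $F$ is $0$ and that of $s$ is $-2$. On
$y=0$ we have $H=x^{12}p_x^4$ and $F=2x^3p_x$, so $h$ takes a nonzero constant value $h_0$ there. The derivative
$\partial h/\partial p_y=-84y^3h/F$ has order $3$, so $h-h_0$ has order at most $3$. The order of $G$ is therefore at
most
$$-2i+3\cdot\frac{13i}{22}=-\frac{5i}{22}.$$
As $G$ has no pole, $i=0$. Then only the exponent $e=0$ can occur.
\end{proof}

\begin{pro}\label{pro:central}
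Every differential operator with coefficients in $\C[[x,y]]$ which commutes with $V$ is a polynomial in $V$.
\end{pro}
\begin{proof}
Let $P\neq0$ be such an operator, of order at most $N$. The coefficient $21y^3$ of $\partial_y$ in $V$ is invertible in
$\cS$, so we can write uniquely $P=\sum_kQ_kV^k$ with $Q_k\in\cS$. This coefficient does not depend on $x$, so
$[V,\cS]\subset\cS$. Hence each $Q_k$ commutes with $V$.

The leading terms $\lt(Q_k)F^k$ have different degrees in $p_y$ and cannot cancel. So $\lt(P)$ is a sum of some of them.
It is also a polynomial. By Lemmas \ref{lem:lead} and \ref{lem:classical}, $\lt(P)=cF^m$ with $0\leq m\leq N$. In
particular $\nu(P)=m(2-\kappa)$. The operator $P-cV^m$ satisfies the same hypotheses, and it is either zero or has a larger
value of $\nu$. After at most $N+1$ such subtractions we reach zero.
\end{proof}

This brings us to the second main result.

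\begin{thm}\label{thm:counter}
Let $F$ and $H$ be the commuting polynomials (\ref{eq:FH}). Let $*$ be any star product, given by smooth bidifferential
operators, for the standard Poisson bracket on a neighborhood of the origin of $\R^4$. Suppose that
$$\widehat F=F+O(\hbar),\qquad \widehat G=G+O(\hbar),\qquad \widehat F*\widehat G=\widehat G*\widehat F .$$
Then the Taylor series of $G$ at the origin is a power series in $F$. In particular $G\neq H$, so the completely integrable
system $(F,H)$ has no quantization. If $G$ is analytic, then $dF\wedge dG=0$ near the origin.
\end{thm}
\begin{proof}
All star products for this bracket on a ball are equivalent, by operators congruent to the identity modulo $\hbar$
\cite{Fed2}. We may therefore use the normal ordered product, in which $p_x=\hbar\partial_x$ and $p_y=\hbar\partial_y$. Take
Taylor series at the origin and grade by the total degree in $p_x,p_y,\hbar$. This places us in the algebra
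$$\C[[x,y,p_x,p_y,\hbar]]=\prod_{m\geq0}\hbar^m\cD_{\leq m},$$
where $\cD_{\leq m}$ is the space of operators of order at most $m$ with coefficients in $\C[[x,y]]$.

The element $\widehat F$ has no component of degree zero. Its component of degree one is $\hbar(v+\psi)$ for some
$\psi\in\C[[x,y]]$. After subtracting a multiple of $\hbar$ from $\widehat F$, we may assume that $\psi(0)=0$. Let $\hbar^mP$ be
the lowest component of $\widehat G$. Then $P$ commutes with $V=v+\psi$, so $P=\sum_{k\leq m}c_kV^k$ by Proposition
\ref{pro:central}. The element
$$\widehat G-\sum_{k\leq m}c_k\hbar^{m-k}\widehat F^{*k}$$
again commutes with $\widehat F$, and it begins in degree greater than $m$. By induction $\widehat G$ is a power series in $\hbar$
and $\widehat F$. Reducing modulo $\hbar$ proves the theorem.
\end{proof}

\noindent{\bf Remark.} The proof uses only Taylor series, so the theorem holds equally for polynomial, holomorphic and formal
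quantizations. In the setting of Theorem \ref{thm:main}, an obstruction of this kind is excluded by Theorem \ref{thm:kollar}.

\section{Appendix and open questions}

The following computation was used in Lemma \ref{lem:linear}.

\begin{lem}\label{lem:appendix}
If $r$ is a homogeneous rational function of weight $-1$ and $v(r)=c\,abx/y^2$ with $c\in\C$, then $c=0$.
\end{lem}
\begin{proof}
Put $z=x/y$, $r=\rho(z)/y$ and $\pi(z)=z(z-3)(z+4)$. By (\ref{eq:cof}), $v(z)=2y^2\pi(z)$, and the equation becomes
$$2\pi\rho'-21\rho=c\,\pi .$$
Suppose that $\rho$ has a pole of order $k\geq1$ at $z_0$. Then $z_0$ is a root of $\pi$ and $2k\pi'(z_0)+21=0$. The values of
$\pi'$ at the roots are $-12$, $21$ and $28$, and none of them gives a positive integer $k$. So $\rho$ is a polynomial. Comparing
degrees shows that $\deg\rho\leq1$, so that $\rho'$ is constant. In the identity $(2\rho'-c)\pi=21\rho$, the left-hand side is zero
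or has degree three. Hence $\rho=0$ and $c=0$.
\end{proof}

Several problems remain.

\medskip
{\bf Question 1}: Is every smooth real integrable system with compact fibers and nondegenerate singularities quantizable? The proof of
Theorem \ref{thm:main} suggests looking for a real substitute for Theorem \ref{thm:kollar}.

\medskip
{\bf Question 2}: The Hamiltonian in Theorem \ref{thm:counter} is linear in the momenta. Is there a similar example in which it is the
sum of a nondegenerate kinetic energy and a potential?

\medskip
{\bf Question 3}: Outside the situation of Theorem \ref{thm:diff}, our quantum Hamiltonians are formal series in $\hbar$. When can they
be defined for numerical values of $\hbar$, as they can for the elliptic Calogero--Moser and Ruijsenaars systems?

\medskip
{\bf Question 4}: Suppose that a Lagrangian fibration is described by a Lax matrix with a classical dynamical $r$-matrix. Do the commuting
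elements of Theorem \ref{thm:main} always arise from transfer matrices of a dynamical quantum groupoid in the sense of \cite{Xu}?

\end{document}
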